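\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{theorema}{THEOREM}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem*{conj}{CONJECTURE}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}

\begin{document}
\title{Conductors and Degrees of Irreducible Characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

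\begin{abstract}
Let $\chi$ be an irreducible character of a finite group, and let
$p^a>1$ be the $p$-part of its conductor. Hung, Navarro and Tiep
conjectured that $[\Q_{p^a}(\chi):\Q_p(\chi)]$ divides $\chi(1)$. We
prove this for every odd prime $p$. This classifies the fields of
values of the irreducible characters whose degree has a given $p$-part,
and it settles the earlier conjecture of Navarro and Tiep on
characters of $p'$-degree. For $p=2$ we prove the conjecture when the
field extension is cyclic, and up to a factor of $2$ in general.
\end{abstract}

\maketitle

\section{Introduction}

Isaacs, Liebeck, Navarro and Tiep \cite{ILNT} showed that most
quadratic fields of even discriminant cannot be generated by the values
of an irreducible character of odd degree. Navarro and Tiep \cite{NT}
then found all the fields that such characters generate. They
conjectured an analogous answer for characters of degree prime to an odd
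prime $p$, and reduced it to a statement about quasi-simple groups.

Hung, Navarro and Tiep \cite{HNT} extended the problem to all degrees.
Write $\Q_m$ for the $m$-th cyclotomic field and $\nu_p$ for the
$p$-adic valuation. The conductor $c(\F)$ of an abelian number field
$\F$ is the least $m$ with $\F\subseteq\Q_m$, and we put
$\F_{p^a}:=\F\Q_{p^a}$ and $c(\chi):=c(\Q(\chi))$. By
\cite[Theorem~A]{HNT}, if $a=\nu_p(c(\F))$ and
$b\ge\nu_p([\F_{p^a}:\F])$, then $\F=\Q(\chi)$ for some irreducible
character $\chi$ with $\nu_p(\chi(1))=b$. Their Conjecture~B says that no
smaller $b$ is possible.

\begin{conj}[Hung--Navarro--Tiep]
If $G$ is a finite group, $\chi\in\Irr(G)$ and $a:=\nu_p(c(\chi))\ge1$,
then $[\Q_{p^a}(\chi):\Q_p(\chi)]$ divides $\chi(1)$.
\end{conj}

In \cite{HNT} this is proved for $p$-solvable groups, alternating
groups, general linear and unitary groups, and special linear and
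unitary groups with center of $p'$-order. Zhou and Liu \cite{ZL} have
since obtained a stronger inequality for $p$-solvable groups, and Hung
\cite{H} has related results on Deligne--Lusztig characters. To our
knowledge, for odd $p$ the conjecture has remained open even when
$p\nmid\chi(1)$. Our main result settles it.

\begin{theorema}\label{A}
Let $p$ be an odd prime, $G$ a finite group, and $\chi\in\Irr(G)$ with
$a:=\nu_p(c(\chi))\ge1$. Then $[\Q_{p^a}(\chi):\Q_p(\chi)]$ divides
$\chi(1)$.
\end{theorema}

The existence theorem of \cite{HNT} therefore becomes a classification.

\begin{theorema}\label{B}
Let $p$ be an odd prime, $\F$ an abelian number field,
$a:=\nu_p(c(\F))$, and $b\ge0$ an integer. There are a finite group $G$
and $\chi\in\Irr(G)$ with $\Q(\chi)=\F$ and $\nu_p(\chi(1))=b$ if and
only if
\[\nu_p([\F_{p^a}:\F])\le b.\]
\end{theorema}

The case $b=0$ proves Conjecture~B3 of \cite{NT}. For example, a cyclic
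field of odd prime degree $p$ is the field of values of an irreducible
character of $p'$-degree exactly when its conductor is prime to $p$ or
equal to $p^2$.

At the prime $2$ we obtain the following.

\begin{theorema}\label{C}
Let $G$ be a finite group, $\chi\in\Irr(G)$, $a:=\nu_2(c(\chi))$ and
$E:=\Gal(\Q_{2^a}(\chi)/\Q(\chi))$. Then the exponent of $E$ divides
$\chi(1)$. Consequently:
\begin{enumerate}
\item[(a)] $|E|$ divides $2\chi(1)$;
\item[(b)] $|E|$ divides $\chi(1)$, except possibly when $a\ge3$ and
$\Q(\chi)\cap\Q_{2^a}$ is a real subfield of $\Q_{2^{a-1}}$.
\end{enumerate}
\end{theorema}

We do not prove the conjecture in the exceptional case of (b), which is
the case where $E$ is not cyclic. There the least possible value of
$\chi(1)_2$ for a given field is determined only to be $|E|/2$ or $|E|$.
In particular, we do not decide whether $\Q(\chi)=\Q(\sqrt6)$ forces
$4\mid\chi(1)$.

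All three theorems come from one statement, which holds for every prime.

\begin{theorema}\label{D}
Let $p$ be a prime, $G$ a finite group and $\chi\in\Irr(G)$. Let $r>1$
be an integer coprime to $|G|$ such that $r\equiv1\pmod p$ and
$\chi(g^r)=\chi(g)$ for all $g\in G$. Then $c(\chi)_p$ divides
$r^{\chi(1)}-1$.
\end{theorema}

The proof uses the classification of finite simple groups. Taking $r$
prime, we realize $\chi$ over the field of $r$ elements and reduce to
almost quasi-simple groups, following the pattern of Aschbacher's theorem
\cite{As}. The first step of this reduction is Cram's lemma \cite{Cr},
which is also used in \cite{HNT}. The main new point is the treatment of
almost quasi-simple groups. If a Galois automorphism fixes $\chi$, its
component at $p$ is controlled by its components at the primes
$\ell\ne p$, and these can be handled one at a time. The classical device
of comparing determinants then removes almost all need to understand
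outer automorphisms. For $p=2$ and $\chi(1)$ odd, Theorem~\ref{D} is due
to Navarro and Tiep \cite[Theorem~A1]{NT}, and we use their result.

Section~\ref{s2} treats almost quasi-simple groups and Section~\ref{s3}
completes the proof of Theorem~\ref{D}. The other theorems are deduced
in Section~\ref{s4}.

\section{Theorem \ref{D} for almost quasi-simple groups}\label{s2}

We use the notation of \cite{Is} for characters. Let
\[\cG:=\Gal(\Q^{\rm ab}/\Q)=\prod_\ell\Z_\ell^\times,\]
where $\Z_\ell$ is the ring of $\ell$-adic integers. The component
$\sigma_\ell$ of $\sigma\in\cG$ acts as $\sigma$ on roots of unity of
$\ell$-power order and fixes those of $\ell'$-order. A
\emph{$p$-element} of $\cG$ is an element of its Sylow pro-$p$ subgroup.
For $j\ge1$ put $U_j:=1+p^j\Z_p\le\Z_p^\times$. Then $U_j$ fixes a
character $\chi$ if and only if $c(\chi)_p\le p^j$.

\begin{lem}\label{det}
Let $N\trianglelefteq G$ and $\chi\in\Irr(G)$, with $\theta:=\chi_N$
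irreducible. Let $\sigma\in\cG$ fix $\chi$, let $\ell$ be any prime, and
let $\tau\in\Z_\ell^\times$ fix $\theta$.
\begin{enumerate}
\item[(a)] There is a unique linear $\lambda\in\Irr(G/N)$ with
$\chi^\tau=\lambda\chi$, and $\lambda^\sigma=\lambda$.
\item[(b)] If $\tau$ is a power of $\sigma_\ell$, then
$\chi^{\tau^k}=\lambda^k\chi$ for all $k$, and $\lambda^{\chi(1)}=1$.
\end{enumerate}
In particular, if $\sigma_\ell$ fixes $\theta$, then
$\sigma_\ell^{\chi(1)}$ fixes $\chi$.
\end{lem}

\begin{proof}
Gallagher's theorem \cite[6.17]{Is} gives the existence and uniqueness
of $\lambda$. Since $\sigma$ and $\tau$ commute,
$\lambda^\sigma\chi=\lambda\chi$, and (a) follows.

A linear character fixed by $\sigma$ has its $\ell$-part fixed by
$\sigma$, so it is fixed by $\sigma_\ell$. Hence in (b), $\tau$ fixes both
$\lambda$ and $\det\chi$. The first fact gives
$\chi^{\tau^k}=\lambda^k\chi$. The second gives
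$\det\chi=\det(\lambda\chi)=\lambda^{\chi(1)}\det\chi$.
\end{proof}

For the rest of this section we assume the following.

\begin{hyp}\label{hyp}
The character $\chi\in\Irr(G)$ is faithful of degree $n$, and either $p$
is odd or $n$ is even. The subgroup $S\trianglelefteq G$ is quasi-simple,
$G/S$ is a $p$-group, and $\theta:=\chi_S$ is irreducible. Finally,
$\sigma\in\cG$ is a $p$-element fixing $\chi$.
\end{hyp}

Our goal is to show that $\sigma_p^n$ fixes $\chi$. Call a prime
$\ell\ne p$ \emph{active} if $\sigma_\ell^n\ne1$. Since $\sigma^n$ fixes
$\chi$, it suffices to prove that
\begin{equation}\label{goal}
\sigma_\ell^n\text{ fixes }\chi\text{ for every active prime }\ell.
\end{equation}
For $\ell\ne p$, the kernel of $\Z_\ell^\times\to(\Z/\ell\Z)^\times$ is a
pro-$\ell$ group, so $\sigma_\ell$ has the same order as its image modulo
$\ell$. This order is a power of $p$ dividing $\ell-1$. Hence every
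active prime satisfies $\ell\equiv1\pmod{2p}$, and in particular
$\ell\ge5$. Moreover, $5$ can be active only if $p=2$ and
$n\equiv2\pmod4$.

\begin{lem}\label{sq}
Let $\ell$ be active. Suppose that for every $\ell'$-element $x\in G$,
every $\ell$-element $v\in C_S(x)$ and every integer $k$ prime to $\ell$,
the elements $v$ and $v^{k^2}$ are conjugate in $C_S(x)$. Then
$\sigma_\ell^n$ fixes $\chi$.
\end{lem}

\begin{proof}
Every $g\in G$ has the form $xv$ as in the statement, because $G/S$ is a
$p$-group. For a suitable $k$ we have
$\chi(g)^{\sigma_\ell^2}=\chi(xv^{k^2})=\chi(g)$. Now $\sigma_\ell^n$ is a
power of $\sigma_\ell^2$, since $\sigma_\ell$ has odd order or $n$ is even.
\end{proof}

\begin{pro}\label{alt}
If $S$ is $\Alt_m$ or $2.\Alt_m$ with $m\ge7$, then $\sigma_p^n$ fixes
$\chi$.
\end{pro}

\begin{proof}
Let $\Sigma\ge S$ be $\Sym_m$ or a double cover of $\Sym_m$, respectively,
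and use bars for images in $\Sym_m$. Take $\ell,x,v,k$ as in
Lemma~\ref{sq}. Then $x$ acts on $S$ as some $\ell'$-element
$x_0\in\Sigma$. The permutations $\bar x_0\bar v$ and $\bar x_0\bar v^k$
generate the same cyclic group, so the first is conjugated to the second
by some $\bar\pi$ with $\pi\in\Sigma$. Comparing $\ell$-parts and
$\ell'$-parts, and using that $\ell$ is odd, we see that $v^\pi=v^k$ and
that $[\pi,x_0]$ is central of order at most $2$. So $\pi^2$ lies in
$C_S(x)$ and conjugates $v$ to $v^{k^2}$. Lemma~\ref{sq} gives
\eqref{goal}.
\end{proof}

We say that $S$ is of \emph{Lie type} if it is a quotient of $\bG^F$,
where $\bG$ is a simple simply connected algebraic group and $F$ is a
Steinberg endomorphism. We call $S$ \emph{exceptional} if it is neither of
Lie type nor one of the groups in Proposition~\ref{alt}. By the
classification and \cite[\S6.1]{GLS}, the exceptional groups are the
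sporadic groups and their covers, the Tits group, and finitely many
exceptional covers of other simple groups. For these we need only
information on conjugacy classes.

\begin{lem}\label{data}
Let $S$ be exceptional, or a Suzuki or Ree group in characteristic $p$.
Let $\ell\equiv1\pmod{2p}$ be a prime.
\begin{enumerate}
\item[(a)] If $p$ is odd, then $S$ has no element of order $p^2\ell$.
\item[(b)] Let $p=2$, and let $\alpha$ be an automorphism of $S$ of
$2$-power order which centralizes $Z(S)$ and an element of order $\ell$.
Then $\alpha^2$ is induced by an element of $S$ of order dividing $4$.
\end{enumerate}
\end{lem}

\begin{proof}
For exceptional $S$ these are statements about the element orders and
power maps listed in \cite{At}. For (a), the element orders of $S/Z(S)$
are at most $119$, and $63$ and $117$ do not occur. This leaves the case
where $p=3$ divides $|Z(S)|$ and $S/Z(S)$ has an element of order $3\ell$.
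It arises only for $Suz$, $Fi_{22}$, $Fi_{24}'$ and ${}^2E_6(2)$, and there
such elements keep their order in the triple cover.

For (b), $\alpha$ has order at most $8$ and $\alpha^2$ is inner, which
suffices if $|Z(S)|$ is odd. If $4$ divides $|Z(S)|$, then $\alpha^2=1$. If
$|Z(S)|_2=2$, we need only consider $\alpha$ of order $8$. This can occur
only for $Suz$, $Co_1$, $B$, $F_4(2)$ and ${}^2E_6(2)$, and there
$\alpha^2$ lifts to an element of order $4$.

In ${}^2G_2(q)$, the centralizer of an element of prime order $\ell\ge5$
is a torus. The groups ${}^2B_2(q)$ and ${}^2F_4(q)$ have outer
automorphism groups of odd order. In them, the centralizer of a
nontrivial semisimple element is a torus or has semisimple part of type
$A_1$, $A_2$ or $B_2$ (see \cite{Sh} for ${}^2F_4$). So its $2$-elements
have order at most $4$.
\end{proof}

\begin{pro}\label{small}
If $S$ is as in Lemma~\ref{data}, then $\sigma_p^n$ fixes $\chi$.
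\end{pro}

\begin{proof}
Suppose that $p$ is odd. Let $g\in S$ have $p$-part $y$ and $p'$-part $v$.
If no prime $\ell\equiv1\pmod{2p}$ divides $o(v)$, then $\sigma$ and
$\sigma_p$ agree on $\Q_{o(g)}$. Otherwise $y^p=1$ by Lemma~\ref{data}(a),
and $\sigma_p\in U_1$ is trivial on $\Q_{o(g)}$. In both cases $\sigma_p$
fixes $\theta(g)$, and Lemma~\ref{det} applies.

Suppose that $p=2$. Let $g\in G$ have $2$-part $y$ and $2'$-part $v\in S$.
If no active prime divides $o(v)$, then $\sigma^n$ and $\sigma_2^n$ agree on
$\Q_{o(g)}$, so $\sigma_2^n$ fixes $\chi(g)$. Otherwise we apply
Lemma~\ref{data}(b). By Schur's lemma $C_G(S)=Z(G)$, so $y^2=y_1z$ with
$y_1^4=1$ and $z\in Z(G)$ a $2$-element. Since $\chi(z)/n$ is a root of
unity of order $o(z)$ fixed by $\sigma$, we have
$\sigma_2\equiv1\pmod{o(z)}$. Hence $\sigma_2^2\equiv1$ modulo
$\max(8,2\,o(z))$, which is a multiple of $o(y)$. So $\sigma_2^2$ is trivial
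on $\Q_{o(g)}$, and again $\sigma_2^n$ fixes $\chi(g)$.
\end{proof}

Now let $S$ be of Lie type. Put $H:=\bG^F$, let $H^*$ be the dual group,
and view $\theta$ as a character of $H$. It lies in a rational Lusztig
series $\cE(H,s)$, for a semisimple $s\in H^*$ that is unique up to
conjugacy. We use four standard facts; see
\cite[\S\S2.2, 2.6, 3.3]{GM}. In the last two, $\bL$ is an $F$-stable Levi
subgroup of $\bG$ and ${}^*R_\bL^\bG$ is Lusztig restriction.
\begin{enumerate}
\item[(L1)] If $\tau\in\cG$ raises the $|H|$-th roots of unity to the
$k$-th power, then $\theta^\tau\in\cE(H,s^k)$.
\item[(L2)] The part of $|H^*:C_{H^*}(s)|$ prime to the characteristic
divides $\theta(1)$.
\item[(L3)] Each irreducible constituent of ${}^*R_\bL^\bG\theta$ lies in a
series $\cE(\bL^F,s')$ with $o(s')=o(s)$. Its central character on
$Z(\bL)^F$ therefore has order dividing $o(s)$.
\item[(L4)] If $g\in\bL^F$ has semisimple part $t$ and
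$C_\bG^\circ(t)\le\bL$, then $\theta(g)=({}^*R_\bL^\bG\theta)(g)$.
\end{enumerate}

\begin{lem}\label{fields}
Let $\mathbf K$ be a connected reductive group with connected center,
defined over $\F_q$ with Frobenius map $F$. If
$\varphi\in\cE(\mathbf K^F,t)$, then
$\Q(\varphi)\subseteq\Q_{o(t)}\Q_{60}(\sqrt q)$. If moreover
$8\nmid\varphi(1)$, then $\Q(\varphi)\subseteq\Q_{o(t)}\Q_{12}$.
\end{lem}

\begin{proof}
Let $\varphi$ have Jordan decomposition $(t,\psi)$, so that $\psi$ is a
unipotent character of the centralizer of $t$ and $\psi(1)$ divides
$\varphi(1)$. By the theorem of Srinivasan and Vinroot \cite{SV},
$\varphi^\tau$ has Jordan decomposition $(t^k,\psi^\tau)$, where
$\tau\in\cG$ acts as the $k$-th power map. Hence
$\Q(\varphi)\subseteq\Q_{o(t)}(\psi)$.

Now $\psi$ is a product of unipotent characters of simple algebraic groups
over fields $\F_{q^i}$. By Geck \cite{Ge} (see also \cite[\S4.5]{GM}), each
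factor has field of values $\Q$, $\Q_3$, $\Q_4$, $\Q_5$ or
$\Q(\sqrt{\pm q^i})$. The last two kinds arise only from $E_8[\zeta^j]$,
from the Harish-Chandra series of $E_7[\pm\xi]$, and from the principal
series characters $\phi_{512,*}$ of $E_7$ and $\phi_{4096,*}$ of $E_8$. All
of these have degree divisible by $8$, for every $q$
\cite[\S13.9]{Ca}.
\end{proof}

\begin{pro}\label{defining}
If $S$ is of Lie type in characteristic $p$, then $\sigma_p^n$ fixes $\chi$.
\end{pro}

\begin{proof}
By Proposition~\ref{small}, we may assume that $F$ is a Frobenius map. Take
a regular embedding $\bG\le\mathbf K$ and a character
$\varphi\in\Irr(\mathbf K^F)$ above $\theta$. The index $|\mathbf K^F:H|$ is
prime to $p$, and hence so is $\varphi(1)/n$. Put $j:=1$ if $p$ is odd. If
$p=2$, put $j:=2$ when $8\nmid n$ and $j:=3$ when $8\mid n$.

Semisimple elements have $p'$-order, and $\Q_{60}(\sqrt q)$ is abelian of
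$2$-power degree over $\Q$. So Lemma~\ref{fields} shows that the pro-$p$
group $U_j$ fixes $\varphi$. The number of irreducible constituents of
$\varphi_H$ is prime to $p$, so $U_j$ fixes one of them. They all have the
same field of values, and therefore $U_j$ fixes $\theta$.

If $\sigma_p\in U_j$, which is automatic for odd $p$, we are done by
Lemma~\ref{det}. So let $p=2$ and $\sigma_2\notin U_j$. For $\tau\in U_j$,
write $\chi^\tau=\lambda\chi$ as in Lemma~\ref{det}(a). The character
$\lambda$ has $2$-power order and is fixed by $\sigma$, so
$\lambda^{2^{j-1}}=1$. Thus $\tau$ fixes $\lambda$, and $\tau^{2^{j-1}}$
fixes $\chi$. It follows that $U_{2j-1}$ fixes $\chi$. Finally
$\sigma_2^n\in U_3$ because $n$ is even, and $\sigma_2^n\in U_5$ if
$8\mid n$.
\end{proof}

The next result is the heart of the proof. Case~2 of its argument uses
Lusztig restriction in a way familiar from the work of Geck and Hiss on
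basic sets \cite{GH}.

\begin{pro}\label{cross}
If $S$ is of Lie type in characteristic different from $p$, then
$\sigma_p^n$ fixes $\chi$.
\end{pro}

\begin{proof}
Let $\sigma$ raise the $|H|$-th roots of unity to the $k$-th power. Since
$\theta^\sigma=\theta$, the elements $s$ and $s^k$ are conjugate in $H^*$
by (L1). So the order of $\sigma$ on $\Q_{o(s)}$ divides
$|N_{H^*}(\langle s\rangle):C_{H^*}(s)|$. This order is a power of $p$, so
it divides $n$ by (L2). Thus $\sigma^n$ is trivial on $\Q_{o(s)}$, and
\[\text{no active prime divides }o(s).\]
Let $\ell$ be active. We verify \eqref{goal} in three cases. Since
$\ell\ge5$, the prime $\ell$ is good for $\bG$ outside the first case.

\smallskip
\emph{Case 1: $\ell=5$ and $\bG$ has type $E_8$.} Here $n\equiv2\pmod4$ and
$Z(\bG)=1$. By Lemma~\ref{fields},
$\Q(\theta)\subseteq\Q_{o(s)}\Q_{12}$. So $\sigma_5$ fixes $\theta$, and
Lemma~\ref{det} applies.

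\smallskip
\emph{Case 2: $\ell$ is good and is not the characteristic.} Let $g\in H$
have $\ell$-part $v$ and $\ell'$-part $x$. The group $\bL:=C_\bG(v)$ is
connected because $\bG$ is simply connected \cite[Theorem~8.1]{St}. It is a
Levi subgroup because $\ell$ is good \cite[\S2]{GH}.

For $i$ prime to $\ell$, the element $v$ is a power of the semisimple part
of $xv^i$, so (L4) applies to $xv^i$. Also $v\in Z(\bL)^F$ and
$\ell\nmid o(s)$. By (L3), $v$ lies in the kernel of every constituent of
${}^*R_\bL^\bG\theta$. Therefore
\[\theta(xv^i)=({}^*R_\bL^\bG\theta)(xv^i)=({}^*R_\bL^\bG\theta)(x),\]
which does not depend on $i$. So $\sigma_\ell$ fixes $\theta$, and
Lemma~\ref{det} applies.

\smallskip
\emph{Case 3: $\ell$ is good and is the characteristic.} We check the
hypothesis of Lemma~\ref{sq}. Let $x\in G$ be an $\ell'$-element and
$v\in C_S(x)$ an $\ell$-element. As $\ell\ge5$, the group $H$ is the
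universal cover of $S$, and $Z(H)$ is an $\ell'$-group. So $x$ acts on $H$
and fixes the unique $\ell$-element $\hat v$ above $v$.

Let $\mathbf R$ be the Weil restriction of $\bG$ to the prime field, so that
$H=\mathbf R(\F_\ell)$. Geometrically, $\mathbf R$ is a direct product of
copies of $\bG$. The inner-diagonal, graph and field automorphisms generate
$\mathrm{Aut}(H)$ \cite[\S2.5]{GLS}, and they all come from the finite group
of $\F_\ell$-automorphisms of $\mathbf R$. Hence $x$ acts on $H$ as an
$\F_\ell$-automorphism of $\mathbf R$ of $\ell'$-order. Its fixed-point group
$\mathbf C$ is connected reductive \cite[Theorem~8.1]{St}, and
$\mathbf C(\F_\ell)=C_H(x)$. Geometrically, $\mathbf C$ is a product of
fixed-point groups of semisimple automorphisms of $\bG$. So it has no factor
of type $E_8$ unless $\bG$ has type $E_8$, in which case $\ell\ge7$.

Tiep and Zalesskii \cite{TZ} prove the following. If a finite connected
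reductive group in characteristic $\ell$ has no composition factor
$E_7(2^f)$, $E_8(2^f)$ or $E_8(5^f)$, then its complex representations can
be realized over a quadratic extension of a field unramified above $\ell$.
Thus every square in the inertia group $\Z_\ell^\times$ fixes every
character of $C_H(x)$. So $\hat v$ is conjugate in $C_H(x)$ to
$\hat v^{i^2}$ for all $i$ prime to $\ell$. Passing to $S$, we may apply
Lemma~\ref{sq}.
\end{proof}

Propositions \ref{alt}, \ref{small}, \ref{defining} and \ref{cross} cover all
quasi-simple groups. We have proved:

\begin{thm}\label{aqs}
Under Hypothesis~\ref{hyp}, $\sigma_p^n$ fixes $\chi$. \qed
\end{thm}

\section{Theorem \ref{D}}\label{s3}

Suppose that $r$ is a prime, and fix an isomorphism from
$\overline{\F}_r^{\,\times}$ onto the group of complex roots of unity of
$r'$-order. For an $r'$-element $h\in\GL_m(r)$, let $\beta(h)$ be the sum of
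the lifts of its eigenvalues. If $K\le\GL_m(r)$ is an absolutely irreducible
$r'$-group, then $\beta_K\in\Irr(K)$ and $\beta(h^r)=\beta(h)$ for all
$h\in K$. Conversely, every irreducible character $\varphi$ of an
$r'$-group with $\varphi(h^r)=\varphi(h)$ for all $h$ is afforded in this way
by a representation over $\F_r$ \cite[9.14 and 15.13]{Is}.

The following calculation is the usual formula for tensor induced
characters.

\begin{lem}\label{cycle}
Let $W$ be a finite-dimensional $\F_r$-space, $h\in\GL(W)$ an $r'$-element,
and $e\ge1$ an integer prime to $r$. Define $u\in\GL(W^{\otimes e})$ by
\[u(w_1\otimes\cdots\otimes w_e)=hw_e\otimes w_1\otimes\cdots\otimes w_{e-1}.\]
Then $\beta(u)=\beta(h)$.
\end{lem}

\begin{proof}
Over $\overline{\F}_r$, take a basis of eigenvectors of $h$. Then $u$ permutes
the lines spanned by their tensor products. On a cycle of length $f>1$, the
eigenvalues of $u$ are all the $f$-th roots of some scalar, so their lifts
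sum to zero. The fixed lines are spanned by the vectors $w^{\otimes e}$, and
on these $u$ has the eigenvalues of $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
We use induction on $n:=\chi(1)$, for all $G$ and $r$ at once. We may assume
that $\chi$ is faithful. If $n=1$, the order of $\chi$ divides $r-1$. If $p=2$
and $n$ is odd, then $\Q_{c(\chi)_2}\subseteq\Q(\chi)$ by
\cite[Theorem~A1]{NT}, so $c(\chi)_2$ divides $r-1$. Assume from now on that
$n>1$, and that $p$ is odd or $n$ is even.

Only the class of $r$ modulo $p|G|$ matters, so by Dirichlet's theorem we may
take $r$ to be prime. Let $\rho\in\cG$ have components $\rho_\ell=r$ for
$\ell\ne r$ and $\rho_r=1$. Let $\sigma$ be the projection of $\rho$ to the
Sylow pro-$p$ subgroup of $\cG$. Then $\rho$ and $\sigma$ fix $\chi$, and
$\sigma_p=r$. The element $\sigma_p^n$ topologically generates $U_j$, where
$p^j=(r^n-1)_p$. So the assertion of the theorem is equivalent to saying that
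$\sigma_p^n$ fixes $\chi$.

\smallskip
\emph{Step 1. We may assume that $\chi_N$ is homogeneous for all
$N\trianglelefteq G$.}

Suppose that a constituent $\theta$ of $\chi_N$ has inertia group $T<G$, and
let $\psi\in\Irr(T)$ be the Clifford correspondent of $\chi$ over $\theta$. The
action of $\rho$ on the $|G:T|$ constituents of $\chi_N$ commutes with the
transitive action of $G$. So all $\rho$-orbits have the same length $d$, and $d$
divides $|G:T|$. Now $\rho^d$ fixes $\chi$ and $\theta$, hence $\psi$. By
induction $c(\psi)_p$ divides $r^{d\psi(1)}-1$, which divides $r^n-1$. As
$\chi=\psi^G$, the conductor $c(\chi)$ divides $c(\psi)$, and the theorem holds
in this case.

\smallskip
We now regard $G$ as an absolutely irreducible subgroup of $\GL(V)$, where
$V=\F_r^n$ and $\chi=\beta_G$. The induction hypothesis gives:
\begin{itemize}
\item[$(*)$] If $m$ is a proper divisor of $n$ and $K\le\GL_m(r)$ is an
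absolutely irreducible $r'$-group, then $\sigma_p^n$ fixes $\beta(h)$ for all
$h\in K$.
\end{itemize}

\smallskip
\emph{Step 2. We may assume that $\chi_N$ is irreducible for every non-central
$N\trianglelefteq G$.}

Write $\chi_N=e\theta$. Then $\theta(1)>1$ since $N$ is not central. Suppose that
$e>1$. As $\rho$ fixes $\theta$, this character is afforded by an absolutely
irreducible $\F_rN$-module $W$. Thus $V=W\otimes M$ with $\dim M=e$, and $N$ spans
$\End(W)\otimes1$. By the Skolem--Noether theorem, every $g\in G$ has the form
$g_1\otimes g_2$ with $g_1\in\GL(W)$ and $g_2\in\GL(M)$, unique up to scalars.

For $i=1,2$, the set $K_i$ of all $g_i$ that arise is a group. Modulo scalars it
is a quotient of $G$, so it is an $r'$-group. It is absolutely irreducible because
$G$ is. Since $\chi(g)=\beta(g_1)\beta(g_2)$, the theorem follows from $(*)$.

\smallskip
\emph{Step 3. We may assume that the Fitting subgroup $N$ of $G$ is central.}

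Otherwise $\chi_N$ is irreducible, so it is the product of an irreducible character
of $O_p(N)$ and one of $O_{p'}(N)$. Both factors are fixed by $\sigma$. The
automorphism $\sigma_p$ acts as $\sigma$ on the first factor and trivially on the
second. So $\sigma_p$ fixes $\chi_N$, and Lemma~\ref{det} applies.

\smallskip
\emph{Step 4. We may assume that $G$ has a normal quasi-simple subgroup $S$ with
$\chi_S$ irreducible.}

Since $G$ is non-abelian and its Fitting subgroup is central, $G$ has a component.
Let $S_1,\dots,S_t$ be its conjugates. By Step~2, their product is absolutely
irreducible on $V$. Suppose that $t>1$. Each $\chi_{S_i}$ is a multiple of a
$\rho$-fixed irreducible character, so $S_i$ spans a full matrix algebra over $\F_r$.
These algebras commute and generate $\End(V)$. Hence
$V=W_1\otimes\cdots\otimes W_t$, where $S_i$ spans $\End(W_i)$ and all the $W_i$ have
the same dimension $m$. Note that $m$ is a proper divisor of $n=m^t$.

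Let $g\in G$. It permutes the algebras $\End(W_i)$. By the Skolem--Noether theorem,
$g=\bigotimes_Og_O$, where $O$ runs over the orbits of $\langle g\rangle$ on
$\{1,\dots,t\}$ and $g_O$ acts on $\bigotimes_{i\in O}W_i$. Each $g_O$ is an
$r'$-element, because $g_O^{o(g)}$ is scalar.

Fix $O$, say $O=\{1,\dots,e\}$ in cyclic order, and note that $e$ divides $o(g)$.
Again by Skolem--Noether, $g_O$ is given by isomorphisms $W_i\to W_{i+1}$, with indices
modulo $e$. If we use the first $e-1$ of these to identify $W_2,\dots,W_e$ with $W_1$,
then $g_O$ takes the form in Lemma~\ref{cycle} for some $h\in\GL(W_1)$. Since
$g_O^e=h\otimes\cdots\otimes h$, the element $h$ has $r'$-order and normalizes $S_1$.
By $(*)$, applied to $\langle S_1,h\rangle$, the number $\beta(g_O)=\beta(h)$ is fixed
by $\sigma_p^n$. So is $\chi(g)=\prod_O\beta(g_O)$. We may therefore assume that $t=1$.

\smallskip
\emph{Step 5. Conclusion.}

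Let $P/S$ be a Sylow $p$-subgroup of $G/S$, and put $\tau:=\sigma_p^n$. By
Theorem~\ref{aqs}, $\tau$ fixes $\chi_P$. In particular it fixes $\chi_S$, so
$\chi^\tau=\lambda\chi$ with $\lambda\in\Irr(G/S)$ linear. As $\tau$ is a $p$-element,
Lemma~\ref{det}(b) shows that $\lambda$ has $p$-power order. Also
$\lambda_P\chi_P=\chi_P$, so $\lambda_P=1$ by Gallagher's theorem. Hence $\lambda=1$,
and $\tau$ fixes $\chi$.
\end{proof}

\section{Theorems \ref{A}, \ref{B} and \ref{C}}\label{s4}

In terms of Galois groups, Theorem~\ref{D} reads as follows.

\begin{thm}\label{exp}
Let $p$ be any prime and $\chi\in\Irr(G)$, with $a:=\nu_p(c(\chi))\ge1$. Then the
exponent of $E:=\Gal(\Q_{p^a}(\chi)/\Q_p(\chi))$ divides $\chi(1)$.
\end{thm}

\begin{proof}
Extend $\gamma\in E$ to $\Q_{|G|}$. There it raises the $|G|$-th roots of unity to the
$r$-th power, for some $r>1$ coprime to $|G|$. Since $\gamma$ fixes $\Q_p(\chi)$, we have
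$r\equiv1\pmod p$ and $\chi(g^r)=\chi(g)$ for all $g\in G$. By Theorem~\ref{D},
$r^{\chi(1)}\equiv1\pmod{p^a}$. So $\gamma^{\chi(1)}$ is trivial on $\Q_{p^a}$ as well as
on $\Q(\chi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Restriction embeds $E$ in $\Gal(\Q_{p^a}/\Q_p)$, which is cyclic for odd $p$. So $|E|$
equals the exponent of $E$, and Theorem~\ref{exp} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Sufficiency is \cite[Theorem~A]{HNT}. For necessity we may assume that $a\ge1$. Let
$\F=\Q(\chi)$. Since $[\Q_p(\chi):\Q(\chi)]$ divides $p-1$, the $p$-part of
$[\F_{p^a}:\F]$ is $[\Q_{p^a}(\chi):\Q_p(\chi)]$. This divides $\chi(1)$ by
Theorem~\ref{A}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
There is nothing to prove if $a=0$. Otherwise the statement on the exponent is
Theorem~\ref{exp}, because $\Q_2=\Q$. Identify $E$ with the subgroup of
$(\Z/2^a\Z)^\times$ that fixes $\Q(\chi)\cap\Q_{2^a}$. The elements of $E$ that are
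congruent to $1$ modulo $4$ form a cyclic subgroup of index at most $2$, which gives (a).

If $E$ is cyclic, then $|E|$ divides $\chi(1)$. If not, then $a\ge3$ and $E$ contains the
unique four-group $\{\pm1,\ \pm1+2^{a-1}\}$. The fixed field of this group is the maximal
real subfield of $\Q_{2^{a-1}}$, which gives (b).
\end{proof}

\end{document}
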